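\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,enumitem}
\usepackage[T1]{fontenc}
\setlist[enumerate]{label=$(\roman*)$}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Max}{\operatorname{Max}}
\newcommand{\HT}{\operatorname{ht}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Tag}[1]{\href{https://stacks.math.columbia.edu/tag/#1}{\texttt{#1}}}
\newcommand{\citestacks}[1]{\cite[Tag \Tag{#1}]{stacks}}

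\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Fact}[Thm]{Fact}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Clm}[Thm]{Claim}
\newtheorem{Ques}[Thm]{Question}

\title{A global Cohen structure theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every quasi-excellent ring becomes a quotient of an excellent regular ring after an \'etale cover followed by a regular extension that preserves the maximal spectrum. There is no restriction on the characteristic or the dimension. Thus a Noetherian ring is quasi-excellent if and only if it has a faithfully flat regular map to a quotient of an excellent regular ring. We also prove that, up to a faithfully flat extension, being a quotient of a regular ring lifts from $A/I$ to an $I$-adically complete Noetherian ring $A$. Finally, we determine which Noetherian rings have a faithfully flat map with complete intersection fibers to a quotient of a regular ring.
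\end{abstract}

\maketitle

\section{Introduction}

Cohen's structure theorem \cite{Cohen} presents every Noetherian complete local ring as a quotient of a regular local ring. We study the corresponding global problem.

\begin{Ques}\label{ques}
Which Noetherian rings are quotients of regular rings, at least after a Noetherian cover that does not change their singularities?
\end{Ques}

With ``Gorenstein'' or ``Cohen--Macaulay'' in place of ``regular,'' the quotients were characterized by Kawasaki \cite{Kaw02,Kaw08}. In particular, a finite-dimensional Noetherian ring is a quotient of a Gorenstein ring exactly when it has a dualizing complex, as Sharp had conjectured. Lyu \cite{Lyu23} extended this to infinite dimension. He also proved that being a quotient of a Gorenstein ring lifts from $A/I$ to an $I$-adically complete Noetherian ring $A$, and deduced, using a theorem of Hinich \cite{Hinich}, that a quasi-excellent ring is \'etale-locally such a quotient. See \cite{Lyu25} for the semilocal lifting problem in the Cohen--Macaulay case.

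Much less is known for regular rings. Gabber showed that $F$-finite Noetherian rings are quotients of regular rings \cite[Remark 13.6]{Gabber}. Heitmann and Jorgensen \cite{HJ} showed the same for one-dimensional local complete intersection domains, and gave a three-dimensional counterexample. A semilocal ring can be covered by its completion, but in general the product of the completions at the maximal ideals is not Noetherian.

We answer Question \ref{ques} for all quasi-excellent rings. The covers we need are a global version of the \emph{gonflements} of \cite[Chapitre IX, Appendice]{Bourbaki}.

\begin{Def}\label{def:inflation}
A map $R\to R'$ of Noetherian rings is an \emph{inflation} if
\begin{enumerate}
\item it is regular, that is, flat with geometrically regular fibers;
\item $\fp R'$ is prime for every $\fp\in\Spec(R)$; and
\item $\fm\mapsto\fm R'$ is a homeomorphism $\Max(R)\to\Max(R')$.
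\end{enumerate}
\end{Def}

An inflation is faithfully flat and preserves the dimension. The basic example is Nagata's extension $R\to R(x)$. Our main result is the following.

\begin{Thm}[=Theorem \ref{thm:main}]\label{thm:main0}
Let $A$ be a quasi-excellent ring. There exist ring maps
\[
A\longrightarrow A'\longrightarrow B\longleftarrow S
\]
such that $A\to A'$ is \'etale and faithfully flat, $A'\to B$ is an inflation, $S\to B$ is surjective, and $S$ is an excellent regular ring that is regular over $\bZ$.
\end{Thm}

This characterizes quasi-excellence: the quasi-excellent rings are exactly the Noetherian rings that have a faithfully flat regular map to a quotient of an excellent regular ring (Corollary \ref{cor:qe}). The \'etale cover cannot be omitted (Remark \ref{rem:etale}).

The same methods give a version of Cohen's theorem for adic rings. Compared with the lifting theorem of \cite{Lyu23}, the ambient ring is regular instead of Gorenstein, at the cost of an extension of $A$.

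\begin{Thm}[=Theorem \ref{thm:lift}]\label{thm:lift0}
Let $A$ be a Noetherian ring that is complete with respect to an ideal $I$, and suppose $A/I$ is a quotient of a regular ring. There is a faithfully flat, $I$-adically complete $A$-algebra $B$ such that $A/I\to B/IB$ is an inflation and $B$ is a quotient of a regular ring.
\end{Thm}

If the fibers of the cover are allowed to be locally complete intersections (\emph{lci}), we obtain a necessary and sufficient condition, parallel to those of Kawasaki.

\begin{Thm}[=Theorem \ref{thm:char}]\label{thm:char0}
A Noetherian ring $A$ has a faithfully flat map with lci fibers to a quotient of a regular ring if and only if the following hold.
\begin{enumerate}
\item The formal fibers of the local rings of $A$ are lci.
\item For each prime $\fp$, $\Spec(A/\fp)$ has a nonempty lci open subscheme.
\item The number of relations in a minimal Cohen presentation of $A_\fp^\wedge$ is bounded independently of $\fp$.
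\end{enumerate}
\end{Thm}

Along the way we show that every lci ring of bounded codimension has an inflation that is a regular ring modulo a regular sequence (Corollary \ref{cor:ci}); this applies to the example of \cite{HJ}. We also show that every regular $\bF_p$-algebra has an inflation that lifts to characteristic zero (Corollary \ref{cor:liftregular}).

Let us describe the argument. As in \cite[\S 1]{HJ}, we build the regular ring one infinitesimal neighborhood at a time. The obstructions lie in groups $\Ext^1(F,N)$, where $N$ is finite and $F$ is the conormal module of a presentation by a large polynomial ring. In the relevant cases $F$ is flat but need not be projective. We show that it is Mittag-Leffler (Theorem \ref{thm:ML}), which allows us to kill a class in $\Ext^1(F,N)$ without leaving Noetherian, or quasi-excellent, rings. Doing so creates new obstructions, but they are of the same kind and the same size. A transfinite iteration modeled on that of Eklof and Trlifaj \cite{ET} then removes all of them (Theorem \ref{thm:kill}).\\

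Inflations are constructed in \S\ref{sec:infl} and used to kill obstructions in \S\ref{sec:kill}. The Mittag-Leffler property is established in \S\ref{sec:ML}. Theorem \ref{thm:lift0} is proved in \S\ref{sec:lift}, and \S\ref{sec:ci} treats complete intersections. Theorems \ref{thm:main0} and \ref{thm:char0} occupy \S\ref{sec:qe} and \S\ref{sec:char}.\\

Regular, lci, and quasi-excellent rings are Noetherian by convention, possibly of infinite dimension. A \emph{finitely generated ring} is a $\bZ$-algebra of finite type. We write $L_{B/A}$ for the cotangent complex, and $D_n(B/A,M)$ and $D^n(B/A,M)$ for Andr\'e--Quillen homology and cohomology. We use the Jacobi--Zariski sequences freely, as well as compatibility with localization, flat base change, and filtered colimits. The remaining background is collected below.

\begin{Fact}[see \cite{Andre,Illusie,Avr99}]\label{fact:AQ}
Let $A\to B$ be a map of Noetherian rings.
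\begin{enumerate}
\item If the map is of finite type, $L_{B/A}$ is pseudo-coherent. For a pseudo-coherent $C\in D(B)$ and each $n$, the function $\fq\mapsto\dim H_n(C\otimes^L k(\fq))$ is bounded and upper semicontinuous.
\item The map is regular if and only if $L_{B/A}$ is a flat module in degree $0$.
\item If the map is flat with lci fibers, or if $A=\bZ$ and $B$ is lci, then $D_n(B/A,-)=0$ for $n\geq2$. A local ring $(B,\fn,l)$ is lci as soon as $D_2(B/\bZ,l)=D_3(l/B,l)$ or $D_3(B/\bZ,l)=D_4(l/B,l)$ vanishes \cite[VI.27 and XVII.13]{Andre}.
\item If $A\to(B,\fn,l)$ is a surjection of local rings, its kernel is generated by a regular sequence if and only if $D_2(B/A,l)=0$. In that case $D_n(B/A,-)=0$ for $n\geq 2$.
\end{enumerate}
\end{Fact}

\begin{Fact}
We refer to the following theorems on Noetherian rings by name.
\begin{enumerate}
\item (Andr\'e \cite{AndreLoc}) A local map $A\to(B,\fn,l)$ is flat with geometrically regular closed fiber if and only if $D_1(B/A,l)=0$. If $A$ is quasi-excellent, such a map is regular.
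\item (Avramov \cite{Avr75}) For a flat local map $A\to B$, the ring $B$ is lci if and only if $A$ and the closed fiber are.
\item (Gabber \cite[Main Theorem 1]{KS}) If $A$ is $I$-adically complete and $A/I$ is quasi-excellent, then $A$ is quasi-excellent.
\item (Popescu \citestacks{07GC}) A regular map is a filtered colimit of smooth maps.
\end{enumerate}
\end{Fact}

\begin{Fact}[{\cite[II.2]{RG}}]\label{fact:ML}
A module $F$ is \emph{Mittag-Leffler} if $F\otimes\prod M_i\to\prod(F\otimes M_i)$ is injective for all families $(M_i)$.
\begin{enumerate}
\item Free modules and finitely presented modules are Mittag-Leffler. The property is preserved by direct sums, pure submodules, and base change, and it descends along faithfully flat ring maps \citestacks{05A5}.
\item\label{ML:countable} In a flat Mittag-Leffler module, every countable subset lies in a countably generated pure submodule, and all such submodules are projective.
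\item\label{ML:content} A flat module $F$ is Mittag-Leffler if and only if for every finite free module $G$ and $x\in G\otimes F$, there is a smallest submodule $G'\subseteq G$ with $x\in G'\otimes F$.
\end{enumerate}
\end{Fact}

\section{Inflations}\label{sec:infl}

Inflations are stable under composition. If $R\to R'$ is an inflation, so is $R/I\to R'/IR'$ for each ideal $I$. For local results close to the next lemma, see \cite{Doretti}.

\begin{Lem}\label{lem:colim}
Let $(R_i)$ be a directed system of Noetherian rings whose transition maps are inflations, and let $R=\colim R_i$. Then $R$ is Noetherian and each $R_i\to R$ is an inflation. If all $R_i$ are quasi-excellent, so is $R$.
\end{Lem}
\begin{proof}
We may assume there is a least index $0$. Prime ideals of $R_i$ extend to prime ideals of $R$, and maximal ideals to maximal ideals.

Let $\fP\in\Spec(R)$ and $\fP_i=\fP\cap R_i$. The sets $\{\fm\in\Max(R_0)\mid\fP_i\subseteq\fm R_i\}$ are closed and nonempty, and they decrease with $i$. By quasi-compactness they have a common point $\fm$. Thus $\fP\subseteq\fm R$, and $\HT\fP_i\leq\HT\fm R_i=\HT\fm$ for all $i$. Choose $i$ with $\HT\fP_i$ maximal. For $j\geq i$ the prime $\fP_iR_j\subseteq\fP_j$ has height $\HT\fP_i$ by flatness, so it equals $\fP_j$. Hence $\fP=\fP_iR$. All primes of $R$ are therefore finitely generated, and $R$ is Noetherian.

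We have also seen that every maximal ideal of $R$ is extended from $R_0$. For $f\in R_i$, we have $f\in\fm R$ if and only if $f\in\fm R_i$, which is a closed condition on $\fm\in\Max(R_0)$. So $\Max(R)\cong\Max(R_0)$. Since $L_{R/R_0}=\colim L_{R_i/R_0}\otimes_{R_i} R$ is a flat module, $R_0\to R$ is an inflation. The same applies to each $R_i\to R$.

Suppose all $R_i$ are quasi-excellent. An $R$-algebra $C$ of finite type has the form $C_i\otimes_{R_i}R$ with $C_i$ of finite type over $R_i$. As $C_i\to C$ is regular, the regular locus of $C$ is the preimage of that of $C_i$, hence open. For $\fn\in\Max(R)$, the maps $R_i\to R_\fn^\wedge$ are regular by Andr\'e's theorem. Thus $L_{R_\fn^\wedge/R}=\colim L_{R_\fn^\wedge/R_i}$ is a flat module, and $R$ is a G-ring.
\end{proof}

\begin{Lem}\label{lem:basic}
Let $R$ be a Noetherian ring and $0\to R\xrightarrow{e} T\to Q\to0$ an exact sequence of modules with $Q$ flat and Mittag-Leffler. Put
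\[
C=\big(\Sym_R(T)/(e(1)-1)\big)[x_1,x_2,\dots],\qquad W=C\setminus\bigcup_{\fm\in\Max(R)}\fm C,
\]
and $R'=W^{-1}C$. Then $R\to R'$ is an inflation, it factors $R$-linearly through $e$, and
$\Omega_{R'/R}\cong(Q\oplus R^{(\bN)})\otimes_RR'$.
If $R$ is quasi-excellent, so is $R'$.
\end{Lem}
\begin{proof}
The factorization and the formula for $\Omega$ are immediate. We will use the following observation. Let $R_1\to R_2$ be a map between two inflations of $R$, and suppose $R_2$ is a localization of a filtered colimit of polynomial $R_1$-algebras. Then $R_1\to R_2$ is an inflation. Indeed, it is regular and identifies the maximal spectra. A prime extends to a prime or to the unit ideal, and the second case is excluded because maximal ideals extend to maximal ideals.

Let $R(x_1,\dots,x_n)$ be the localization of $R[x_1,\dots,x_n]$ at the polynomials whose coefficients generate the unit ideal. Its maximal ideals are the extensions of those of $R$ \cite[\S 6]{Nagata}, and it follows that it is an inflation of $R$. By the observation and Lemma \ref{lem:colim}, the union $R(x_1,x_2,\dots)$ is an inflation of $R$, quasi-excellent if $R$ is.

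By Fact \ref{fact:ML}\ref{ML:countable}, $Q$ is the directed union of its countably generated pure submodules $Q_i$, which are projective. Let $T_i\subseteq T$ be the preimage of $Q_i$, and define $C_i,W_i,R'_i$ from $T_i$ as in the statement. Then $T_i\cong R\oplus Q_i$, and $Q_i\oplus R^{(\bN)}\cong R^{(\bN)}$ by Eilenberg's swindle. Hence $C_i$ is a polynomial ring and $R_i'\cong R(x_1,x_2,\dots)$.

If $Q_i\subseteq Q_j$, then $T_j/T_i=Q_j/Q_i$ is flat, so it is a filtered colimit of finite free modules. Pulling back $T_j$ to these modules, we see that $C_j$ is a filtered colimit of polynomial $C_i$-algebras. In particular $C_i\to C_j$ is faithfully flat, so $W_i=W_j\cap C_i$ and $W=\bigcup W_i$. Thus $R'=\colim R'_i$, and the transition maps are inflations by the observation. Now apply Lemma \ref{lem:colim}.
\end{proof}

\section{Vanishing of obstructions}\label{sec:kill}

In this section $\lambda$ is an infinite cardinal. A module is \emph{$\lambda$-generated} if it has a generating set of cardinality at most $\lambda$. Over a Noetherian ring this property passes to submodules. So a $\lambda$-generated flat module has a resolution by $\lambda$-generated free modules. Its syzygies are pure in free modules, hence flat and Mittag-Leffler.

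\begin{Lem}\label{lem:efface}
Let $R$ be a Noetherian ring, $F$ a $\lambda$-generated flat Mittag-Leffler module, $N$ a finite module, and $\xi\in\Ext^1_R(F,N)$. There is an exact sequence $0\to R\to T\to Q\to0$, with $Q$ a $\lambda$-generated flat Mittag-Leffler module, such that $\xi$ maps to zero in $\Ext^1_R(F,N\otimes_RT)$.
\end{Lem}
\begin{proof}
Choose resolutions $G_\bullet\to F$ by $\lambda$-generated free modules and $N_\bullet\to N$ by finite free modules. Let $K=G_\bullet\otimes N_\bullet^\vee$, so
\[
K_n=\bigoplus_{j\geq0}G_{n+j}\otimes N_j^\vee\qquad(n\in\bZ).
\]
For every module $M$ we have $\Hom^\bullet(K,M)=\Hom^\bullet(G_\bullet,N_\bullet\otimes M)$. When $M$ is flat, $H^1$ of this complex is $\Ext^1_R(F,N\otimes M)$.

As $G_\bullet\to F$ is a quasi-isomorphism of K-flat complexes, $K\otimes M\to F\otimes N_\bullet^\vee\otimes M$ is a quasi-isomorphism for every $M$. The target lives in homological degrees $\leq0$. Therefore
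\[
H_n(K\otimes M)=0\quad(n>0),\qquad H_0(K\otimes M)\subseteq F\otimes N_0^\vee\otimes M.
\]
Let $Q=\coker(d\colon K_1\to K_0)$, which is $\lambda$-generated. The first formula shows that $K_{\geq0}$ is a free resolution of $Q$ and that $Q$ is flat. The kernel of $Q\otimes M\to K_{-1}\otimes M$ is $H_0(K\otimes M)$, so the second formula shows that $Q\to K_{-1}\oplus(F\otimes N_0^\vee)$ is universally injective. Thus $Q$ is Mittag-Leffler.

Represent $\xi$ by a cocycle $c\colon K_1\to R$ and put
\[
T=(R\oplus K_0)/\{(c(x),-dx)\mid x\in K_1\}.
\]
Since $H_1(K)=0$, the map $R\to T$ is injective, with cokernel $Q$. In particular $T$ is flat. By construction $c$ becomes a coboundary in $\Hom^\bullet(K,T)$.
\end{proof}

\begin{Thm}\label{thm:kill}
Let $R$ be a Noetherian ring and $\lambda$ an infinite cardinal. There is an inflation $R\to R^+$ such that for every finite $R^+$-module $N$ and every $n\geq1$,
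\begin{enumerate}
\item\label{kill:F} $\Ext^n_R(F,N)=0$ for all $\lambda$-generated flat Mittag-Leffler $R$-modules $F$;
\item\label{kill:D} $D^n(R^+/R,N)=0$.
\end{enumerate}
If $R$ is quasi-excellent, so is $R^+$.
\end{Thm}
\begin{proof}
Let $\kappa$ be the successor cardinal of $\lambda$. We construct a chain of inflations $(R_\alpha)_{\alpha\leq\kappa}$ with $R_0=R$. At limit ordinals we take colimits, using Lemma \ref{lem:colim}. Given $R_\alpha$, consider a set of representatives for the triples $(F,N,\xi)$ over $R_\alpha$ as in Lemma \ref{lem:efface}, with the resulting extensions $T_\xi$ of $Q_\xi$ by $R_\alpha$. Push out $\bigoplus T_\xi$ along the sum map $\bigoplus R_\alpha\to R_\alpha$. This gives an extension of $\bigoplus Q_\xi$ by $R_\alpha$, and we let $R_{\alpha+1}$ be the ring that Lemma \ref{lem:basic} attaches to it. Each $\xi$ maps to zero in $\Ext^1_{R_\alpha}(F,N\otimes R_{\alpha+1})$. Put $R^+=R_\kappa$. It is quasi-excellent if $R$ is.

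We prove \ref{kill:F} with $R$ replaced by $R_\alpha$, for any $\alpha<\kappa$. Passing to syzygies, we may assume $n=1$. Write $N=N_\beta\otimes_{R_\beta}R^+$ with $\alpha\leq\beta<\kappa$ and $N_\beta$ finite over $R_\beta$, and put $N_\gamma=N_\beta\otimes_{R_\beta}R_\gamma$ for $\gamma\geq\beta$. The module $F$ has a resolution by $\lambda$-generated free modules, and $\kappa$ has cofinality greater than $\lambda$. Hence
\[
\Ext^1_{R_\alpha}(F,N)=\colim_{\gamma<\kappa}\Ext^1_{R_\alpha}(F,N_\gamma)
=\colim_{\gamma<\kappa}\Ext^1_{R_\gamma}(F\otimes_{R_\alpha}R_\gamma,N_\gamma).
\]
The map from stage $\gamma$ to stage $\gamma+1$ is zero by construction, so the colimit vanishes.

For \ref{kill:D}, we have $D^n(R^+/R,N)=\Ext^n_{R^+}(\Omega_{R^+/R},N)$. Since all maps in the chain are regular, $\Omega_{R^+/R}$ is the union of the continuous chain of submodules $\Omega_{R_\alpha/R}\otimes R^+$, with successive quotients $\Omega_{R_{\alpha+1}/R_\alpha}\otimes R^+$. By Lemma \ref{lem:basic}, such a quotient is the direct sum of a free module and the modules $Q_\xi\otimes_{R_\alpha}R^+$. By the previous paragraph, $\Ext^n_{R^+}(-,N)$ vanishes on it. Vanishing of $\Ext^n(-,N)$ passes from the successive quotients of a continuous well-ordered chain starting at $0$ to its union; this is Eklof's lemma \cite[Lemma 1]{ET}, applied to a cosyzygy of $N$.
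\end{proof}

\begin{Def}
A map $\Lambda\to R$ of Noetherian rings is \emph{lci} if $D_n(R/\Lambda,-)=0$ for all $n\geq2$; this agrees with the notion in \cite{Avr99}. We call $R$ \emph{unobstructed over $\Lambda$} if $D^2(R/\Lambda,N)=0$ for all finite $R$-modules $N$.
\end{Def}

Write $R=P/J$ with $P$ a polynomial $\Lambda$-algebra in any number of variables. We call $F=J/J^2$ a \emph{conormal module} of $\Lambda\to R$. For each $R$-module $M$ we have $F\otimes M=D_1(R/P,M)$ and an exact sequence
\begin{equation}\label{eq:conormal}
0\to D_1(R/\Lambda,M)\to F\otimes_RM\to\Omega_{P/\Lambda}\otimes_PM.
\end{equation}
In degrees $\geq2$, the (co)homology of $R/\Lambda$ agrees with that of $R/P$. So if $\Lambda\to R$ is lci, then $F$ is flat, $L_{R/P}=F[1]$, and
\begin{equation}\label{eq:D2}
D^2(R/\Lambda,M)=\Ext^1_R(F,M).
\end{equation}

\begin{Cor}\label{cor:unobs}
Let $\Lambda\to R$ be an lci map with a Mittag-Leffler conormal module, for instance a regular map. Then $R$ has an inflation $R^+$ that is unobstructed over both $R$ and $\Lambda$, and is quasi-excellent if $R$ is.
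\end{Cor}
\begin{proof}
For a regular map, $F$ is pure in a free module by \eqref{eq:conormal}, hence Mittag-Leffler. In general, apply Theorem \ref{thm:kill} with $\lambda$ so large that $F$ is $\lambda$-generated. For $N$ finite over $R^+$, the outer terms of the exact sequence
\[
D^2(R^+/R,N)\to D^2(R^+/\Lambda,N)\to D^2(R/\Lambda,N)
\]
vanish, the right one by \eqref{eq:D2}.
\end{proof}

\section{Conormal modules over finitely generated rings}\label{sec:ML}

A Noetherian ring is \emph{CI-quasi-excellent} if it satisfies conditions $(i)$ and $(ii)$ of Theorem \ref{thm:char0}. This class contains the quasi-excellent rings and is stable under quotients and localizations. The goal of this section is the following theorem.

\begin{Thm}\label{thm:ML}
Let $\Lambda\to R$ be an lci map from a finitely generated ring to a CI-quasi-excellent ring. Then its conormal modules are flat and Mittag-Leffler.
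\end{Thm}

By the next lemma, this applies to $\bZ\to R$ for every lci ring $R$, in particular for every regular ring.

\begin{Lem}\label{lem:lciCI}
An lci ring $R$ is CI-quasi-excellent.
\end{Lem}
\begin{proof}
The formal fibers are lci by Avramov's theorem. Let $\overline R=R/\fp$ for a prime $\fp$. Then $D_3(\overline R/\bZ,k(\fq))=D_3(\overline R/R,k(\fq))$ for $\fq\in V(\fp)$. The left side vanishes for $\fq=\fp$, and the vanishing of the right side is an open condition. Conclude by Fact \ref{fact:AQ}$(iii)$.
\end{proof}

\begin{Lem}\label{lem:local}
Let $\Lambda\to R$ be a map from a finitely generated ring to a Noetherian ring. Let $\fq\in\Spec(R)$, and suppose $R_\fq$ has lci formal fibers.
\begin{enumerate}
\item\label{local:lci} If $D_2(R/\Lambda,k(\fq))=0$, then $\Lambda\to R_\fq$ is lci.
\item\label{local:ML} For any conormal module $F$ of $\Lambda\to R$, the $R_\fq$-module $F_\fq$ is Mittag-Leffler.
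\end{enumerate}
\end{Lem}
\begin{proof}
Let $\widehat R=R_\fq^\wedge$ and $k=k(\fq)$, so $D_n(\widehat R/R,-)=0$ for $n\geq2$. We first construct a variant of the Cohen factorizations of \cite{AFH}. Choose a surjection $S\to\widehat R$, where $S$ is a power series ring over a Cohen ring or over a field of characteristic zero. Then $\bZ\to S$ is regular. Write $\Lambda=\bZ[y_1,\dots,y_m]/\fa$, and let $\tilde y_i\in S$ lift the image of $y_i$. The map $\bZ[y]\to S[z_1,\dots,z_m]$ given by $y_i\mapsto\tilde y_i+z_i$ is a base change of $\bZ\to S$. As $S[z]$ is excellent, $\bZ[y]\to S[[z]]$ is regular. With $E=S[[z]]/\fa S[[z]]$ and $z_i\mapsto0$, we obtain a factorization
\[
\Lambda\to E\to\widehat R=E/I
\]
whose first map is regular.

In \ref{local:lci}, we get $D_2(\widehat R/E,k)=D_2(\widehat R/\Lambda,k)=0$. So $I$ is generated by a regular sequence and $\Lambda\to\widehat R$ is lci. For an $R_\fq$-module $M$ and $n\geq2$ it follows that
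$D_n(R/\Lambda,M)\otimes\widehat R=D_n(\widehat R/\Lambda,M\otimes\widehat R)=0$.

For \ref{local:ML}, let $P\to R$ be the presentation defining $F$, and lift it to a $\Lambda$-algebra map $P\to E$. This gives a map
\[
F\otimes_R\widehat R\to(\Omega_{P/\Lambda}\otimes_P\widehat R)\oplus I/I^2.
\]
It is universally injective. This follows from \eqref{eq:conormal}, since for an $\widehat R$-module $M$ both maps in
\[
D_1(R/\Lambda,M)\to D_1(\widehat R/\Lambda,M)\to D_1(\widehat R/E,M)=I/I^2\otimes M
\]
are injective, as $D_2(\widehat R/R,M)=D_1(E/\Lambda,M)=0$. Thus $F\otimes\widehat R$ is Mittag-Leffler, and so is $F_\fq$ by descent.
\end{proof}

For $\Lambda=\bZ$, the following is the openness criterion of Greco and Marinari \cite{GM}.

\begin{Lem}\label{lem:open}
Let $\Lambda\to R$ be a map from a finitely generated ring to a CI-quasi-excellent ring. Then $U=\{\fq\mid D_2(R/\Lambda,k(\fq))=0\}$ is open in $\Spec(R)$, and $\Lambda\to R_f$ is lci whenever $D(f)\subseteq U$.
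\end{Lem}
\begin{proof}
Lemma \ref{lem:local}\ref{local:lci} gives the second assertion and shows that $U$ is stable under generalization. By \citestacks{0541}, it remains to show that for $\fp\in U$, the set $U$ contains a nonempty open subset of $V(\fp)$.

Let $\overline R=R/\fp$, and let $\Lambda_0\subseteq\overline\Lambda\subseteq\overline R$ be the images of $\bZ$ and $\Lambda$. As $\Lambda_0$ is $\bZ$ or a finite field, $\overline\Lambda$ is generically smooth over $\Lambda_0$. Moreover $\overline R$ is lci on a nonempty open set. Hence $D_n(\overline R/\overline\Lambda,k(\fq))=0$ for all $n\geq2$ and all $\fq$ in a nonempty open $V\subseteq V(\fp)$. Let $C$ be the fiber of the composition
\[
L_{R/\Lambda}\otimes^L_R\overline R\to L_{\overline R/\Lambda}\to L_{\overline R/\overline\Lambda}.
\]
The first map has cone $L_{\overline R/R}$ and the second has fiber $L_{\overline\Lambda/\Lambda}\otimes^L_{\overline\Lambda}\overline R$, so $C$ is pseudo-coherent. For $\fq\in V$ we have $D_2(R/\Lambda,k(\fq))=H_2(C\otimes^Lk(\fq))$. This vanishes at $\fp$, hence on an open neighborhood of $\fp$ in $V$.
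\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ML}]
Write $R=P/J$ and $F=J/J^2$. We know that $F$ is flat. For $x_1,\dots,x_n\in J$, let $U(x)$ be the set of primes $\fq$ such that the $x_i$ are linearly independent in $F\otimes k(\fq)$. We first show that $U(x)$ is open.

We have $\fq\in U(x)$ if and only if $R_\fq^n\to F_\fq$ is universally injective. Indeed, write $F_\fq$ as a filtered colimit of finite free modules $G_j$ that receive compatible lifts of this map. If $\fq\in U(x)$, each $R_\fq^n\to G_j$ is injective modulo $\fq$, hence split injective. The converse is clear. In particular $U(x)$ is stable under generalization.

Let $P_0\subseteq P$ be a polynomial subalgebra on finitely many of the variables that contains the $x_i$. Put $\fb=(x_1,\dots,x_n)P_0$ and $\Lambda'=P_0/\fb$. For $k=k(\fq)$ we have $D_2(R/P_0,k)=D_2(R/\Lambda,k)=0$ and $D_1(R/P_0,k)\subseteq F\otimes k$. The maps $P_0\to\Lambda'\to R$ therefore give an exact sequence
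\[
0\to D_2(R/\Lambda',k)\to\fb\otimes_{P_0}k\to F\otimes_Rk.
\]
So $\fq\in U(x)$ if and only if $\dim_k(\fb\otimes_{P_0}k)\geq n$ and $D_2(R/\Lambda',k)=0$. The first condition is closed, and the second is open by Lemma \ref{lem:open}. Thus $U(x)$ is constructible, and therefore open.

Now let $G$ be finite free and $u\in G\otimes F$. Fix a prime $\fq$. By Lemma \ref{lem:local}\ref{local:ML} and Fact \ref{fact:ML}\ref{ML:countable}, the coordinates of $u$ lie in a projective, hence free, pure submodule of $F_\fq$. They therefore lie in a finite free pure submodule, whose basis we may represent by $x_1,\dots,x_n\in J$. As $U(x)$ is open, there is $f\notin\fq$ such that $R_f^n\to F_f$ is universally injective and $u=\sum g_i\otimes x_i$ with $g_i\in G_f$. Then $\sum R_fg_i$ is the smallest submodule $G'\subseteq G_f$ with $u\in G'\otimes F$, and this remains true after further localization. These submodules consequently glue to a smallest submodule $G'\subseteq G$ with $u\in G'\otimes F$. Fact \ref{fact:ML}\ref{ML:content} finishes the proof.
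\end{proof}

\section{Formal lifting of regular presentations}\label{sec:lift}

\begin{Thm}\label{thm:lift}
Let $A$ be a Noetherian ring that is complete with respect to an ideal $I$, and suppose $A/I$ is a quotient of a regular ring. There is a faithfully flat, $I$-adically complete $A$-algebra $B$ such that $A/I\to B/IB$ is an inflation and $B$ is a quotient of a regular ring.
\end{Thm}

The proof rests on two properties of unobstructed algebras. The first is standard deformation theory.

\begin{Lem}\label{lem:flatlift}
Let $A$ be a Noetherian ring, $I$ an ideal, and $C$ a Noetherian ring that is flat and unobstructed over $A/I$. There is a flat, Noetherian, $I$-adically complete $A$-algebra $B$ with $B/IB\cong C$.
\end{Lem}
\begin{proof}
Let $B_n$ be a flat $A/I^n$-algebra lifting $C$. The obstruction to a flat lift of $B_n$ over $A/I^{n+1}$ lies in $D^2(C/(A/I),I^n/I^{n+1}\otimes C)$ by \cite[III.2.1.3.3]{Illusie} and flat base change. This group is zero, so we obtain a compatible system $(B_n)$. Its limit $B$ is complete with $B/I^nB=B_n$ \citestacks{09B8}, Noetherian \citestacks{05GH}, and flat over $A$ \citestacks{0912}.
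\end{proof}

Together with Corollary \ref{cor:unobs}, this gives a global substitute for Cohen rings.

\begin{Cor}\label{cor:liftregular}
Let $A$ be a Noetherian ring, $I$ an ideal, and $A/I\to C$ a regular map of Noetherian rings. There are an inflation $C\to C^+$, with $C^+$ quasi-excellent if $C$ is, and a flat, Noetherian, $I$-adically complete $A$-algebra $B$ with $B/IB\cong C^+$. In particular, every regular $\bF_p$-algebra has an inflation of the form $B/pB$, with $B$ a $p$-torsion-free, $p$-adically complete regular ring.
\end{Cor}

The second property replaces the use of coefficient rings.

\begin{Lem}\label{lem:hull}
Let $\Lambda\to T$ be a map of Noetherian rings, with $T$ complete with respect to an ideal $(t_1,\dots,t_c)$. Suppose $R=T/(t_1,\dots,t_c)$ is unobstructed over $\Lambda$. Then there are a surjection of Noetherian $\Lambda$-algebras $E\to T$ and a regular sequence $s_1,\dots,s_c\in E$ lifting $t_1,\dots,t_c$, such that $E$ is $(s)$-adically complete and $E/(s)=R$.
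\end{Lem}
\begin{proof}
Choose a surjection $P\to T$ from a polynomial $\Lambda$-algebra, and let $J=\ker(P\to R)$. Extend it to $P[s]=P[s_1,\dots,s_c]\to T$ by $s_i\mapsto t_i$, and let $J_1$ be the kernel. Put $\fs=(s_1,\dots,s_c)P[s]$. For any ideal $J'$ of $P[s]$, the first Koszul homology of the quotient is
\begin{equation}\label{eq:koszul}
H_1(s;P[s]/J')=(J'\cap\fs)/\fs J'.
\end{equation}
Call $J'$ \emph{admissible} if $P[s]/J'$ is Noetherian and the image of $J'$ in $P[s]/\fs=P$ is $J$. The ideal $J_1$ is admissible.

\begin{Clm}\label{clm}
Every admissible ideal $J'$ contains an admissible ideal $J''$ with $J''\cap\fs=\fs J'$.
\end{Clm}

Assume the claim for the moment, and choose admissible ideals $J_1\supseteq J_2\supseteq\cdots$ with $J_{n+1}\cap\fs=\fs J_n$. Then $J_n\subseteq J_{n+1}+\fs^n$. This is clear for $n=1$, and for $n>1$ induction gives
\[
J_n=J_{n+1}+(J_n\cap\fs)=J_{n+1}+\fs J_{n-1}\subseteq J_{n+1}+\fs J_n+\fs^n=J_{n+1}+\fs^n.
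\]
So the rings $E_n=P[s]/(J_n+\fs^n)$ satisfy $E_{n+1}/\fs^nE_{n+1}=E_n$ and $E_1=R$. As in the proof of Lemma \ref{lem:flatlift}, $E=\lim E_n$ is Noetherian and complete, with $E/\fs^nE=E_n$. The maps $E_n\to T/(t)^n$ induce a map $E\to T$, which is surjective by completeness.

We have
\[
(J_{n+1}+\fs^{n+1})\cap\fs=\fs J_n+\fs^{n+1}=\fs(J_n+\fs^n).
\]
By \eqref{eq:koszul}, the map $H_1(s;E_{n+1})\to H_1(s;E_n)$ is therefore zero. Thus a Koszul $1$-cycle over $E$ is a boundary modulo every power of $\fs$. By Krull's intersection theorem it is a boundary. So $H_1(s;E)=0$. Since the $s_i$ lie in the Jacobson radical, they form a regular sequence.
\end{proof}

\begin{proof}[Proof of Claim \ref{clm}]
By \eqref{eq:koszul}, $H=(J'\cap\fs)/\fs J'$ is a finite $R$-module. We show that the exact sequence of $P$-modules
\[
0\to H\to J'/\fs J'\to J\to0
\]
splits. Choose generators $g_a$ of $J$ and lifts $g'_a\in J'$, so $g_a-g'_a\in\fs$. Let $G=\bigoplus Pe_a$, let $Z$ be the kernel of the map $G\to J$ with $e_a\mapsto g_a$, and let $Z_0\subseteq Z$ be generated by the elements $g_ae_b-g_be_a$. The description of $D^2$ by Lichtenbaum and Schlessinger \cite{LS} (see \cite[XV.12]{Andre}) reads
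\[
D^2(R/\Lambda,H)=\coker\big(\Hom_P(G,H)\to\Hom_P(Z/Z_0,H)\big).
\]
The map $\psi\colon G\to J'/\fs J'$ with $e_a\mapsto g'_a$ sends $Z$ into $H$. It kills $Z_0$, because
\[
g_ag'_b-g_bg'_a=(g_a-g'_a)g'_b-(g_b-g'_b)g'_a\in\fs J'.
\]
As $R$ is unobstructed, $\psi|_Z$ extends to a map $\theta\colon G\to H$. Then $\psi-\theta$ induces a section $\sigma\colon J\to J'/\fs J'$.

Let $J''\subseteq J'$ be the preimage of $\sigma(J)$. It is a $P$-submodule containing $\fs J'$, hence an ideal of $P[s]$. It maps onto $J$, and $J''\cap\fs=\fs J'$. Finally, $P[s]/J''$ is an extension of the Noetherian module $P[s]/J'$ by $J'/J''\cong H$, so it is Noetherian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
Choose a surjection $R\to A/I$ with $R$ regular, and put $A_1=A\times_{A/I}R$. This ring is Noetherian, since it embeds in the product of its Noetherian quotients $A$ and $R$. Its ideal $I_1=I\times0$ satisfies $A_1/I_1=R$ and $I_1A=I$.

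By Lemma \ref{lem:lciCI}, Theorem \ref{thm:ML}, and Corollary \ref{cor:unobs}, there is an inflation $R\to R^+$ with $R^+$ unobstructed over both $R$ and $\bZ$. Lemma \ref{lem:flatlift} gives a flat, Noetherian, $I_1$-adically complete $A_1$-algebra $B_1$ with $B_1/I_1B_1=R^+$. By Lemma \ref{lem:hull}, $B_1$ is a quotient of a Noetherian ring $E$ with $E/(s)=R^+$, for a regular sequence $s$ in the Jacobson radical. Since $R^+$ is regular, so is $E$.

Put $B=B_1\otimes_{A_1}A$. It is a quotient of $E$, it is flat over $A$ and $I$-adically complete, and $B/IB=R^+\otimes_RA/I$ is an inflation of $A/I$. Every maximal ideal of $A$ contains $I$, so $B$ is faithfully flat over $A$.
\end{proof}

\section{Complete intersections}\label{sec:ci}

\begin{Thm}\label{thm:factor}
Let $\Lambda\to R$ be an lci map from a finitely generated ring to a CI-quasi-excellent ring. Let $c$ be an integer with $\dim D_1(R/\Lambda,k(\fm))\leq c$ for all $\fm\in\Max(R)$. Then there are an inflation $R\to R^+$, with $R^+$ unobstructed over $R$, and an isomorphism of $\Lambda$-algebras
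\[
R^+\cong E/(s_1,\dots,s_c),
\]
where $\Lambda\to E$ is a regular map of Noetherian rings and $s$ is a regular sequence in the Jacobson radical of $E$. If $R$ is quasi-excellent, so is $E$.
\end{Thm}
\begin{proof}
Let $F$ be a conormal module. It is flat and Mittag-Leffler by Theorem \ref{thm:ML}. Apply Lemma \ref{lem:basic} to the split extension $R\oplus F^{\oplus c}$. We get an inflation $R\to R_1$ and $c$ tautological linear maps $F\to R_1$, that is, a map $\varphi\colon F\to R_1^c$.

Let $\fm\in\Max(R)$ and $k=R/\fm$. The field $k_1=R_1/\fm R_1$ is the fraction field of $\Sym_k((F\otimes k)^{\oplus c})[x_1,x_2,\dots]$. Consider the subspace $V=D_1(R/\Lambda,k)$ of $F\otimes k$. In a basis of $V$, the entries of the matrix of $\varphi\colon V\otimes_kk_1\to k_1^c$ are algebraically independent over $k$. As $\dim V\leq c$, this map is injective.

Apply Theorem \ref{thm:kill} to $R_1$, with $\lambda$ so large that $F$ is $\lambda$-generated, and call the result $R^+$. For $N$ finite over $R^+$ and $n\geq1$, we have $\Ext^n_R(F,N)=\Ext^n_{R_1}(F\otimes R_1,N)=0$. Thus $D^2(R/\Lambda,N)=0$ by \eqref{eq:D2}, and $D^2(R_1/R,N)=0$ by the formula for $\Omega_{R_1/R}$. Also $D^2(R^+/R_1,N)=0$. Hence $R^+$ is unobstructed over both $R$ and $\Lambda$.

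Let $N=(R^+)^c$. The map $\varphi$ defines a class in $D^1(R/\Lambda,N)$. Since $D^2(R^+/R,N)=0$, it is the restriction of a class $\eta\in D^1(R^+/\Lambda,N)$. Let $T$ be the corresponding square-zero extension of the $\Lambda$-algebra $R^+$ by $N$, and let $t_1,\dots,t_c$ be the basis of $N$. Lemma \ref{lem:hull} gives a surjection $E\to T$ with $E/(s)=R^+$.

It remains to show that $\Lambda\to E$ is regular. The residue field at a maximal ideal of $E$ has the form $l=R^+/\fm R^+$, with $\fm$ as above. As $R\to R^+$ is regular, $D_1(R^+/\Lambda,l)=V\otimes_kl$. The composition
\[
D_1(R^+/\Lambda,l)\to D_1(R^+/E,l)\to D_1(R^+/T,l)=l^c
\]
is the map induced by $\eta$, hence by $\varphi$. It is therefore injective. The exact sequence
\[
0=D_2(R^+/E,l)\to D_1(E/\Lambda,l)\to D_1(R^+/\Lambda,l)\to D_1(R^+/E,l)
\]
now gives $D_1(E/\Lambda,l)=0$. Since $\Lambda$ is excellent, $\Lambda\to E$ is regular by Andr\'e's theorem. If $R$ is quasi-excellent, then so is $R^+$, and so is $E$ by Gabber's theorem.
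\end{proof}

We next examine the existence of $c$. For a prime $\fq$ of a Noetherian ring $R$, let $r_R(\fq)$ be the minimal number of generators of $I$ in a presentation $R_\fq^\wedge=S/I$, where $(S,\fn)$ is regular local and $I\subseteq\fn^2$. With $k=k(\fq)$, the maps $S\to R_\fq^\wedge\to k$ show that $r_R(\fq)=\dim D_2(k/R,k)$. Put $\delta_R(\fq)=\dim D_1(R/\bZ,k)$. As $D_2(k/\bZ,k)=0$ and $\dim D_1(k/\bZ,k)\leq1$, the maps $\bZ\to R\to k$ give
\begin{equation}\label{eq:delta}
r_R(\fq)\leq\delta_R(\fq)\leq r_R(\fq)+1.
\end{equation}

\begin{Lem}\label{lem:bound}
Let $R$ be a Noetherian ring.
\begin{enumerate}
\item\label{bound:quot} If $\overline R$ is a quotient of $R$, then $|\delta_R-\delta_{\overline R}|$ is bounded on $\Spec(\overline R)$.
\item If $R$ is quasi-excellent or a quotient of a regular ring, $\delta_R$ is bounded.
\item If $\delta_R$ is bounded and $\Lambda\to R$ is a map from a finitely generated ring, then $\fq\mapsto\dim D_1(R/\Lambda,k(\fq))$ is bounded.
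\end{enumerate}
\end{Lem}
\begin{proof}
The first assertion follows from the Jacobi--Zariski sequence of $\bZ\to R\to\overline R$, since $L_{\overline R/R}$ is pseudo-coherent. The third follows in the same way from $\bZ\to\Lambda\to R$. For the second, note that $\delta\leq1$ for a regular ring. This settles quotients of regular rings by \ref{bound:quot}. If $R$ is quasi-excellent, Noetherian induction covers $\Spec(R)$ by finitely many regular schemes $\Spec((R/\fp)_f)$, and \ref{bound:quot} applies again.
\end{proof}

\begin{Cor}\label{cor:ci}
Let $R$ be an lci ring and $c$ an integer with $\operatorname{edim}R_\fm-\dim R_\fm\leq c$ for all $\fm\in\Max(R)$. Then $R$ has an inflation of the form $E/(s_0,\dots,s_c)$, where $E$ is a regular ring that is regular over $\bZ$ and $s$ is a regular sequence. Such a $c$ exists if $R$ is semilocal or excellent.
\end{Cor}
\begin{proof}
Here $r_R(\fm)=\operatorname{edim}R_\fm-\dim R_\fm$. By Lemma \ref{lem:lciCI} and \eqref{eq:delta}, Theorem \ref{thm:factor} applies with $\Lambda=\bZ$ and the bound $c+1$. For excellent $R$, the existence of $c$ follows from Lemma \ref{lem:bound}.
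\end{proof}

For $c=0$, this is a global form of the fact that a complete regular local ring is a hypersurface in an unramified one.

\section{Quasi-excellent rings}\label{sec:qe}

\begin{Thm}\label{thm:main}
Let $A$ be a quasi-excellent ring. There exist a faithfully flat \'etale map $A\to A'$, an inflation $A'\to B$, and a surjection $S\to B$, where $S$ is an excellent regular ring that is regular over $\bZ$. If $A$ is finite-dimensional, so is $S$. If $A$ is lci or Henselian local, one can take $A'=A$.
\end{Thm}

To apply Theorem \ref{thm:factor} we need an lci map from a finitely generated ring. We construct it over a completion and then approximate, following the pattern used for dualizing complexes in \cite{Hinich} and \cite[\S\S 3 and 6]{Lyu23}.

\begin{Lem}\label{lem:model}
Let $A$ be a quasi-excellent ring and $\fp\in\Spec(A)$. There are an \'etale $A$-algebra $A'$, a prime $\fp'$ of $A'$ over $\fp$ with $k(\fp')=k(\fp)$, and an lci map $\Lambda\to A'$ from a finitely generated ring.
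\end{Lem}
\begin{proof}
Let $k=k(\fp)$ and $\widehat A=A_\fp^\wedge$. Write $\widehat A=S/I$ with $S$ local and regular over $\bZ$. By Popescu's theorem, $S=\colim S_i$ with $S_i$ smooth over $\bZ$. Choose finitely many generators of $I$ and finitely many generators of the relations among them. For large $i$, they descend compatibly to elements of $S_i$ and relations among those elements. The ideal $I_i$ generated by these elements then satisfies $I_i\otimes_{S_i}S\cong I$. Put $\Lambda_i=S_i/I_i$, so $\widehat A=\colim\Lambda_i$.

The composition
\[
D_1(\Lambda_i/\bZ,k)\hookrightarrow I_i\otimes_{S_i}k\cong I\otimes_Sk
\]
factors through $D_1(\widehat A/\bZ,k)$. Hence $D_1(\Lambda_i/\bZ,k)\to D_1(\widehat A/\bZ,k)$ is injective. The space $D_2(\widehat A/\bZ,k)=D_2(\widehat A/S,k)$ is finite-dimensional and equals $\colim D_2(\Lambda_i/\bZ,k)$. So $D_2(\Lambda_i/\bZ,k)\to D_2(\widehat A/\bZ,k)$ is surjective for large $i$. Fix such an $i$ and put $\Lambda=\Lambda_i$. The maps $\bZ\to\Lambda\to\widehat A$ give $D_2(\widehat A/\Lambda,k)=0$.

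By Popescu's theorem again, $\Lambda\to\widehat A$ factors through an $A_\fp$-algebra map $C\to\widehat A$ with $C$ smooth over $A_\fp$. We have $D_3(\widehat A/C,k)=0$, since $C$ and $\widehat A$ are both regular over $A$. Thus $D_2(C/\Lambda,k)$ embeds in $D_2(\widehat A/\Lambda,k)$ and is zero.

By \citestacks{07M7}, $C\to k$ lifts to an $A_\fp$-algebra map $C\to A''$, where $A''$ is \'etale over $A_\fp$ and $A''/\fp A''=k$. As $C$ and $A''$ are regular over $A$, we have $D_2(A''/C,k)=0$. Hence $D_2(A''/\Lambda,k)=0$. Spread out $A''$ and the map from $\Lambda$ to an \'etale $A$-algebra $A'$. By Lemma \ref{lem:open}, $\Lambda\to A'$ is lci after inverting one element outside the prime corresponding to $A''\to k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Finitely many of the \'etale algebras in Lemma \ref{lem:model} cover $\Spec(A)$. Taking products, we obtain a faithfully flat \'etale map $A\to A'$ and an lci map $\Lambda\to A'$, where $\Lambda=\bZ[y_1,\dots,y_m]/\fa$. If $A$ is Henselian local, then $A$ is a direct factor of the algebra obtained at the maximal ideal, so we may take $A'=A$. If $A$ is lci, we take $A'=A$ and $\Lambda=\bZ$.

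By Lemma \ref{lem:bound} and Theorem \ref{thm:factor}, $A'$ has an inflation $E/(s)$ with $E$ quasi-excellent and $\Lambda\to E$ regular. Corollary \ref{cor:liftregular} provides a quasi-excellent inflation $E^+$ of $E$, and a flat, Noetherian, $\fa$-adically complete $\bZ[y]$-algebra $S$ with $S/\fa S=E^+$. Put $B=E^+/(s)E^+$. Then $B$ is a quotient of $S$, and $A'\to E/(s)\to B$ is an inflation.

Every maximal ideal of $S$ contains $\fa$. At these ideals the fibers of $\bZ[y]\to S$ are those of $\Lambda\to E^+$, so they are geometrically regular. By Andr\'e's theorem, $\bZ[y]\to S$ is regular. Thus $S$ is a regular ring and is regular over $\bZ$. It is quasi-excellent by Gabber's theorem, hence excellent. Finally, $\dim S-\dim A$ is at most the length of $s$ plus the number of generators of $\fa$ when $\dim A$ is finite.
\end{proof}

\begin{Cor}\label{cor:qe}
A Noetherian ring $A$ is quasi-excellent if and only if there is a faithfully flat regular map $A\to B$ with $B$ a quotient of an excellent regular ring. One can then arrange $\dim B=\dim A$.
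\end{Cor}
\begin{proof}
Necessity and the last assertion follow from Theorem \ref{thm:main}. Conversely, given $B$, the ring $A$ is a G-ring by \cite[Theorem 32.2]{Matsumura}. For $C$ of finite type over $A$, the preimage of the regular locus of $C$ is the regular locus of $C\otimes_AB$, which is open. A faithfully flat ring map induces a quotient map on spectra, so the regular locus of $C$ is open.
\end{proof}

\begin{Rem}\label{rem:etale}
An inflation carries saturated chains of primes to saturated chains, by the dimension formula for flat maps. So if a ring has an inflation that is a quotient of a regular ring, it is catenary. Quasi-excellent rings need not be catenary (see \cite{Greco}), so one cannot always take $A'=A$ in Theorem \ref{thm:main}.
\end{Rem}

\section{Covers with complete intersection fibers}\label{sec:char}

\begin{Thm}\label{thm:char}
For a Noetherian ring $A$, the following are equivalent.
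\begin{enumerate}
\item\label{char:cover} There is a faithfully flat map $A\to B$ with lci fibers, where $B$ is a quotient of a regular ring.
\item\label{char:cond} $A$ is CI-quasi-excellent and the function $r_A$ is bounded.
\end{enumerate}
\end{Thm}
\begin{proof}
We use two consequences of Avramov's theorem. Flat maps of Noetherian rings with lci fibers are stable under composition. If $C\to C'\to C''$ is such a map, $C'$ is Noetherian, and $C'\to C''$ is faithfully flat, then $C\to C'$ is such a map.

Assume \ref{char:cover}. The ring $B$ is CI-quasi-excellent by Lemma \ref{lem:lciCI}. Let $\fq\in\Spec(B)$ lie over $\fp\in\Spec(A)$. The map $A_\fp\to B_\fq^\wedge$ has lci fibers and factors through the faithfully flat map $A_\fp^\wedge\to B_\fq^\wedge$. So $A_\fp$ has lci formal fibers. The preimage of the lci locus of $A/\fp$ is the lci locus of $B/\fp B$, which is open by Lemma \ref{lem:open}. Hence the lci locus of $A/\fp$ is open, and it contains the generic point. Finally, $D_2(B/A,-)=0$ gives $\delta_A(\fp)\leq\delta_B(\fq)$. Thus $r_A$ is bounded by Lemma \ref{lem:bound} and \eqref{eq:delta}.

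Assume \ref{char:cond}. By Noetherian induction, $\Spec(A)$ is covered by finitely many schemes $\Spec(R)$ with $R=(A/\fp)_f$ lci. For each of them we construct a flat $A$-algebra $B$ with lci fibers, which is a quotient of a regular ring and whose spectrum has image containing $\Spec(R)$. The product of these algebras then proves \ref{char:cover}.

The function $\delta_R$ is bounded by Lemma \ref{lem:bound}\ref{bound:quot}. By Theorem \ref{thm:factor} with $\Lambda=\bZ$, there is an inflation $R^+$ of $R$ that is unobstructed over $R$ and is a quotient of a regular ring. Lemma \ref{lem:flatlift} lifts $R^+$ to a flat, Noetherian, $\fp$-adically complete $A_f$-algebra $B_0$. Apply Theorem \ref{thm:lift} to $B_0$. We get a flat, $\fp$-adically complete $A_f$-algebra $B$ that is a quotient of a regular ring, such that $R\to B/\fp B$ is an inflation.

It remains to check the fibers. Let $\fn\in\Max(B)$ lie over $\fq\in\Spec(A)$. Since $\fn\supseteq\fp B$, the closed fiber of $A_\fq\to B_\fn$ is geometrically regular. By Andr\'e's theorem, $A_\fq^\wedge\to B_\fn^\wedge$ is regular. Hence $A_\fq\to B_\fn^\wedge$ has lci fibers, and so does $A_\fq\to B_\fn$.
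\end{proof}

\begin{Rem}
The bound on $r_A$ does not follow from the other conditions. The construction of \cite{Hochster}, applied to complete intersection curve singularities of growing embedding dimension, gives a one-dimensional lci domain $A$ with $r_A$ unbounded. For quasi-excellent $A$, the cover in Theorem \ref{thm:char} can be chosen regular by Corollary \ref{cor:qe}. Our argument does not decide whether this is possible for every ring satisfying \ref{char:cond}.
\end{Rem}

\begin{thebibliography}{And74b}

\bibitem[AFH94]{AFH} L.~L. Avramov, H.-B. Foxby, and B. Herzog, \emph{Structure of local homomorphisms}, J. Algebra \textbf{164} (1994), 124--145.

\bibitem[And74a]{Andre} M. Andr\'e, \emph{Homologie des alg\`ebres commutatives}, Grundlehren Math. Wiss. 206, Springer, 1974.

\bibitem[And74b]{AndreLoc} M. Andr\'e, \emph{Localisation de la lissit\'e formelle}, Manuscripta Math. \textbf{13} (1974), 297--307.

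\bibitem[Avr75]{Avr75} L.~L. Avramov, \emph{Flat morphisms of complete intersections}, Soviet Math. Dokl. \textbf{16} (1975), 1413--1417.

\bibitem[Avr99]{Avr99} L.~L. Avramov, \emph{Locally complete intersection homomorphisms and a conjecture of Quillen on the vanishing of cotangent homology}, Ann. of Math. (2) \textbf{150} (1999), 455--487.

\bibitem[Bou83]{Bourbaki} N. Bourbaki, \emph{Alg\`ebre commutative, Chapitres 8 et 9}, Masson, 1983.

\bibitem[Coh46]{Cohen} I.~S. Cohen, \emph{On the structure and ideal theory of complete local rings}, Trans. Amer. Math. Soc. \textbf{59} (1946), 54--106.

\bibitem[Dor84]{Doretti} L. Doretti, \emph{A note on the ind-excellent rings}, Boll. Un. Mat. Ital. A (6) \textbf{3} (1984).

\bibitem[ET01]{ET} P.~C. Eklof and J. Trlifaj, \emph{How to make Ext vanish}, Bull. London Math. Soc. \textbf{33} (2001), 41--51.

\bibitem[Gab04]{Gabber} O. Gabber, \emph{Notes on some $t$-structures}, Geometric aspects of Dwork theory, de Gruyter, 2004, 711--734.

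\bibitem[GM78]{GM} S. Greco and M.~G. Marinari, \emph{Nagata's criterion and openness of loci for Gorenstein and complete intersection}, Math. Z. \textbf{160} (1978), 207--216.

\bibitem[Gre82]{Greco} S. Greco, \emph{A note on universally catenary rings}, Nagoya Math. J. \textbf{87} (1982), 95--100.

\bibitem[Hin93]{Hinich} V. Hinich, \emph{Rings with approximation property admit a dualizing complex}, Math. Nachr. \textbf{163} (1993), 289--296.

\bibitem[HJ12]{HJ} R.~C. Heitmann and D.~A. Jorgensen, \emph{Are complete intersections complete intersections?}, J. Algebra \textbf{371} (2012), 276--299.

\bibitem[Hoc73]{Hochster} M. Hochster, \emph{Non-openness of loci in Noetherian rings}, Duke Math. J. \textbf{40} (1973), 215--219.

\bibitem[Ill71]{Illusie} L. Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

\bibitem[Kaw02]{Kaw02} T. Kawasaki, \emph{On arithmetic Macaulayfication of Noetherian rings}, Trans. Amer. Math. Soc. \textbf{354} (2002), 123--149.

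\bibitem[Kaw08]{Kaw08} T. Kawasaki, \emph{Finiteness of Cousin cohomologies}, Trans. Amer. Math. Soc. \textbf{360} (2008), 2709--2739.

\bibitem[KS21]{KS} K. Kurano and K. Shimomoto, \emph{Ideal-adic completion of quasi-excellent rings (after Gabber)}, Kyoto J. Math. \textbf{61} (2021), 707--722.

\bibitem[LS67]{LS} S. Lichtenbaum and M. Schlessinger, \emph{The cotangent complex of a morphism}, Trans. Amer. Math. Soc. \textbf{128} (1967), 41--70.

\bibitem[Lyu23]{Lyu23} S. Lyu, \emph{Formal lifting of dualizing complexes and consequences}, arXiv:2311.18196.

\bibitem[Lyu25]{Lyu25} S. Lyu, \emph{$(S_2)$-ifications, semi-Nagata rings, and the lifting problem}, arXiv:2505.00521.

\bibitem[Mat86]{Matsumura} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem[Nag62]{Nagata} M. Nagata, \emph{Local rings}, Interscience, 1962.

\bibitem[RG71]{RG} M. Raynaud and L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

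\bibitem[Stacks]{stacks} The Stacks project authors, \emph{The Stacks project}, \url{https://stacks.math.columbia.edu}.

\end{thebibliography}
\end{document}
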